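\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remarks}{Remarks}
\newcommand{\bz}{\mathbb Z}
\newcommand{\br}{\mathbb R}
\newcommand{\bq}{\mathbb Q}
\newcommand{\ca}{\mathcal A}
\newcommand{\cu}{\mathcal U}
\newcommand{\cv}{\mathcal V}
\newcommand{\cw}{\mathcal W}
\DeclareMathOperator{\diam}{diam}

\title{Exotic homology manifolds of bounded geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a squeezing theorem for certain five-dimensional surgery kernels which keeps the local complexity bounded at every scale. It yields nonresolvable homology $n$--manifolds, $n\ge5$, that are linearly locally contractible and Ahlfors $Q$--regular, for every $Q>n$. For $Q=n$ there are none. As a consequence, the coarse form of Wall's question on Poincar\'e duality groups has a negative answer, even for Gromov hyperbolic spaces.
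\end{abstract}

\maketitle

\section{Introduction}

By a homology $n$--manifold we mean a connected Euclidean neighborhood retract (ENR) $X$ with the local homology of $\br^n$. Its Quinn index $\iota(X)\in1+8\bz$ is a local invariant and is multiplicative under products. For $n\ge5$ it equals $1$ exactly when $X$ is a cell-like image of an $n$--manifold \cite{Q83,Q87}. If $\iota(X)\ne1$, then $X$ is called \emph{exotic}.

A metric space is \emph{linearly locally contractible} (LLC) if there is a $K$ such that every ball of radius $\rho<\diam/K$ contracts in the concentric ball of radius $K\rho$. It is \emph{Ahlfors $Q$--regular} if balls of radius $\rho\le\diam$ have $Q$--dimensional Hausdorff measure comparable to $\rho^Q$. Together these conditions bound the complexity of the space uniformly at all scales. We determine when an exotic homology manifold can satisfy them.

\begin{theorem}[The metric threshold]\label{main}
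Let $n\ge5$, let $i\in1+8\bz$ with $i\ne1$, and let $Q$ be a real number. There is a compact homology $n$--manifold of index $i$ with an LLC, Ahlfors $Q$--regular metric if and only if $Q>n$.
\end{theorem}

Exotic homology manifolds were constructed for $n\ge6$ by Bryant, Ferry, Mio and Weinberger \cite{BFMW}. An extension to $n=5$ was announced by Ferry and Johnston (see \cite{BLW}). The examples are limits of Poincar\'e complexes with finer and finer duality, and each step rests on squeezing in controlled $L$--theory \cite{PQR,PY}. The stability theorem of Pedersen and Yamasaki \cite{PY} has constants which depend on the control polyhedron, and it does not bound the size of the squeezed complex. Since the polyhedron changes at every step, this method does not limit the complexity of the resulting space.

Such a limit matters for the question whether exotic homology manifolds occur naturally, above all as aspherical spaces \cite{Q06}. Wall asked whether every finitely presented Poincar\'e duality group is the fundamental group of a closed aspherical manifold. For hyperbolic groups of dimension at least $6$, Bartels, L\"uck and Weinberger \cite{BLW} reduce this to the computation of an index. The universal cover of a compact aspherical space is \emph{uniformly contractible}: each $\rho$--ball contracts in a concentric ball whose radius depends only on $\rho$. It also has \emph{bounded geometry}: each $\rho$--ball is covered by a number of unit balls depending only on $\rho$. One might hope that these properties force the index to be $1$. They do not.

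\begin{theorem}[Coarse duality spaces which are not manifolds]\label{coarse}
For each $n\ge5$ there is a homology $n$--manifold with a proper, uniformly contractible metric of bounded geometry which is not coarsely equivalent to any topological manifold with a proper, uniformly contractible metric. It can be chosen to have polynomial growth or, if $n\ge6$, to be Gromov hyperbolic.
\end{theorem}

These spaces are coarse Poincar\'e duality spaces in the sense of Kapovich and Kleiner \cite{KK}. We do not construct a group acting on them, so Wall's question itself is not settled here.

As in \cite{BFMW}, the class to be squeezed is $E_8$ times the symmetric signature of a manifold. Subdivision squeezes this class algebraically. The work is to realize the algebra geometrically at bounded cost, with bounds that do not deteriorate under iteration. Section~\ref{algebra} supplies the algebra. In Section~\ref{reglue} we realize elementary matrices by cutting and reglueing a $5$--manifold along a graph of embedded $2$--spheres. Section~\ref{squeeze} proves the squeezing lemma; the sparse dyadic layout used there was suggested by Vidal's multiscale circuits \cite{V}. In Section~\ref{proof} we pass to the limit. The construction uses neither the controlled surgery exact sequence nor $UV^1$ approximation. Section~\ref{variations} treats rescaled limits and the case $Q\le n$, and Section~\ref{bounded} proves Theorem~\ref{coarse}.

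\section{Formations of bounded complexity}\label{algebra}

In this section we set up the bookkeeping. Simplicial complexes are finite, and carry the path metric in which simplices are regular with unit edges. The \emph{valence} is the largest number of simplices at a vertex. In Sections~\ref{algebra}--\ref{squeeze}, ``manifold'' without qualification means a triangulated closed connected oriented PL $5$--manifold. We fix an integer $r$. The letter $K$ denotes a constant depending only on $r$, and $K_C$ one depending only on $r$ and $C$. Both may change from line to line.

We often carry out a local construction at many places at once, by \emph{local choices} (compare \cite{CDMW,MW}). Color the vertices with a bounded number of colors, so that vertices of the same color are far apart compared with the size of the construction. Treat one color at a time, and fix one solution for each isomorphism type of colored configuration. If the valence is bounded, only finitely many local pictures result. Hence the subdivisions used have bounded size, and the maps constructed have bounded Lipschitz constants.

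A \emph{module over} a complex is a finitely generated free abelian group with a basis, each element of which is located at a vertex. A matrix has \emph{radius} $C$ if its entries vanish between basis elements more than $C$ apart. A collection of modules and matrices has \emph{complexity} $C$ if each module has at most $C$ basis elements at a vertex, and each matrix has radius $C$ and entries of absolute value at most $C$. For a Poincar\'e complex, a cobordism or a split exact sequence, the contractions which witness the property count as part of the collection. Relocating modules by a Lipschitz, boundedly finite-to-one map of vertex sets changes complexity by a bounded amount.

Given a family of complexes of bounded valence, repetitions allowed, the families of modules and matrices of uniformly bounded complexity form an additive category $\ca$. Transposition is an involution on $\ca$, so Ranicki's theory \cite{R89} applies. This is our source of uniform estimates. An equation in $L_5(\ca)$ is the same thing as a family of cobordisms of uniformly bounded complexity, and anything that exists in $\ca$ comes with bounds independent of the member of the family.

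For a manifold $M$, let $\sigma(M)$ be the symmetric Poincar\'e structure on its simplicial chain complex \cite{R80}, and put
\[
q(M)=(rE_8)\otimes\sigma(M).
\]
This is a $5$--dimensional quadratic Poincar\'e complex over $M$. For $r<0$, $rE_8$ means $|r|$ copies of $-E_8$. The structure $\sigma$ is given by local formulae and its duality is a local equivalence, so local choices and acyclic carriers give the following.
\begin{itemize}
\item The complexity of $q(M)$ is bounded in terms of the valence. So is that of the cobordism defined by a triangulated oriented $6$--manifold with boundary.
\item An orientation-preserving bi-Lipschitz homeomorphism $M'\to M$ gives a cobordism from $q(M')$ to $q(M)$, of complexity bounded in terms of the valences and the bi-Lipschitz constant.
\end{itemize}

For a module $F$ with basis $\{e_a\}$ and dual basis $\{f_a\}$, let $H(F)=F\oplus F^*$ be the hyperbolic quadratic form. Thus $e_a\cdot f_b=f_b\cdot e_a=\delta_{ab}$, and the other products vanish. A \emph{Lagrangian} is a map $g\colon G\to H(F)$ such that
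\[
0\to G\xrightarrow{\ g\ }H(F)\xrightarrow{\ g^*\ }G^*\to0
\]
is split exact, where $g^*$ is the adjoint. The quadratic structure then vanishes on $G$, since an integral skew-symmetric matrix is $\theta-\theta^*$ for its upper triangle $\theta$. We identify $G$ with its image, and call $(F,G)$ a \emph{formation}. It is \emph{trivial} if $G=F^*$, and a \emph{boundary} if $G$ is the graph of a skew-symmetric map $F\to F^*$. By \cite{R80,R89}, the cobordism group $L_5(\ca)$ is the Witt group of formations. That is, every class is represented by a formation, and two formations have the same class if and only if they become isomorphic after trivial formations and boundaries are added to each.

Two kinds of isometry of $H(F)$ will be called \emph{moves}. A \emph{swap} exchanges $e_a$ with $f_a$ for all $a$ in some subset of the basis. A \emph{shear} is a map $(x,y)\mapsto(x+uy,y)$ with $u\colon F^*\to F$ skew-symmetric.

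\begin{lemma}\label{moves}
If $(F,G)$ and $(F',G')$ have the same class in $L_5(\ca)$, there are an object $A$ and a product of moves of $H(F\oplus F'\oplus A)$ which carries $G\oplus F'^*\oplus A^*$ onto $F^*\oplus G'\oplus A^*$.
\end{lemma}

\begin{proof}
The conclusion defines an equivalence relation $\approx$ which is compatible with direct sums. Trivial formations are $\approx0$. So are boundaries: swap all coordinates and then shear.

It remains to treat isomorphic formations. An isometry $H(F)\to H(F')$ carrying $F$ to $F'$ is a shear followed by $\alpha\oplus(\alpha^*)^{-1}$, for an isomorphism $\alpha\colon F\to F'$. We have
\[
\begin{pmatrix}0&-\alpha^{-1}\\ \alpha&0\end{pmatrix}=
\begin{pmatrix}1&-\alpha^{-1}\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\ \alpha&1\end{pmatrix}
\begin{pmatrix}1&-\alpha^{-1}\\0&1\end{pmatrix}
\]
on $F\oplus F'$. Each factor induces on $H(F\oplus F')$ a shear conjugated by a swap. The product carries $G\oplus F'^*$ onto $F^*\oplus(\alpha\oplus(\alpha^*)^{-1})G$.
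\end{proof}

\section{Reglueing}\label{reglue}

We now realize moves geometrically. A \emph{handle} in a manifold $M$ is a subcomplex PL homeomorphic to $S^2\times D^3$. Let $\cu=\{U_a\}$ be a set of disjoint handles, and let $M^\circ$ be the complement of their interiors. In $H_2(\partial U_a)$ let $e_a$ be the meridian, which bounds in $U_a$, and let $f_a$ be the dual isotropic longitude. Then $H_2(\partial M^\circ)=H(F)$, where $F=F(\cu)$ is the module on the meridians, located at the handles.

A class in $H(F)$ \emph{dies in} $S\subset M$ if it is represented by a cycle in $\partial M^\circ$ which bounds in $M^\circ\cap S$. A Lagrangian \emph{dies within} $\rho$ if each of its basis elements dies in the $\rho$--ball about its location. A handle is \emph{trivial} if it is standardly embedded in a ball which misses the other handles. Its longitude dies in that ball. Adding trivial handles in small balls does not affect the dying of other classes, since a $3$--chain can be pushed off the balls.

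For $\cv\subset\cu$, let $M[\cv]$ be the result of replacing each handle in $\cv$ by the cone on its boundary. There are natural maps $M\to M[\cv]\to M[\cu]$. Up to homotopy, they attach $3$--cells along the cores of the handles.

Let $\Gamma$ be a graph with vertex set $\cu$, whose edges are realized by disjoint tubes $D^1\times D^4$ joining the handles. For a subgraph $\Gamma'$, let $V(\Gamma')\subset M$ be the union of its handles and tubes. Let $W_a$ be $\partial U_a$ minus an open $4$--ball containing the feet of all tubes. For an edge $ab$, join $W_a$ to $W_b$ by a band which runs along that tube and misses the others. The result $W_{ab}$ is a punctured $(S^2\times S^2)\#(S^2\times S^2)$, and it lies in $\partial V(\Gamma')$ whenever $ab\in\Gamma'$.

A \emph{gate} on $ab$ is one of the following isometries of $H_2(W_{ab})$:
\begin{itemize}
\item the exchange of $(e_a,f_a)$ with $(e_b,f_b)$;
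\item the swap of $e_a$ with $f_a$;
\item the elementary shear $f_a\mapsto f_a\pm e_b$, $f_b\mapsto f_b\mp e_a$.
\end{itemize}
Every isometry of the intersection form of $(S^2\times S^2)\#(S^2\times S^2)$ is induced by a diffeomorphism \cite{W64}. So each gate is induced by a PL homeomorphism of $W_{ab}$ fixing the boundary.

A \emph{circuit} consists of subgraphs $\Gamma=\Gamma_0\supset\Gamma_1\supset\dots\supset\Gamma_L=\emptyset$ and, for each $t<L$, a \emph{layer} of gates on pairwise disjoint edges of $\Gamma_t$. Let $\beta_t$ be the product of the first $t$ layers, and put $\beta=\beta_L$. Let $T_a$ be the first $t$ with $a\notin\Gamma_t$.

A \emph{$c$--equivalence} is a homotopy equivalence such that it and its inverse carry sets of diameter $\rho$ to sets of diameter at most $c(\rho+1)$, and the two homotopies have tracks of diameter at most $c$.

\begin{lemma}[Reglueing Lemma]\label{reglueing}
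Suppose that the valence of $M$, and the number of simplices in each handle and each tube, are at most $v$. For every circuit there are a manifold $M_\beta$, with handles indexed by $\cu$, and a map $\ell$ from the vertices of $M$ to those of $M_\beta$, with the following properties. The constant $K_v$ does not depend on the circuit.
\begin{enumerate}
\item The valence of $M_\beta$ and the sizes of its handles are at most $K_v$. There is a $K_v$--Lipschitz degree one map $\psi\colon M_\beta[\cu]\to M[\cu]$, which is a $c$--equivalence for some $c=c(v,L)$. Over any simplex lie at most $K_v(1+\sum_a T_a)$ simplices, the sum being over the handles within distance $K_v$ of it.
\item The map $\ell$ is $K_v$--Lipschitz and at most $K_v$--to-one, and it sends the old handle $U_a$ to within $K_vT_a$ of the new one. If $M$ is located by $\ell$, then $q(M)$ and $q(M_\beta)$ are cobordant with complexity $K_v$ over $M_\beta$.
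\item Suppose that $x$ dies in the $\rho$--ball about a vertex $p$, and that $\beta_Tx$ involves only handles with $T_a\le T$. Then $\beta x$ dies in the $K_v(\rho+T+1)$--ball about $\ell(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $V_t=V(\Gamma_t)$, and consider the PL $6$--manifold
\[
Z=M\times[-1,0]\ \cup\ \bigcup_{t<L}V_t\times[t,t+1].
\]
One boundary component is $M\times\{-1\}$. The other consists of $\overline{M-V_0}\times\{0\}$, the walls $\partial V_t\times[t,t+1]$, and the roofs $\overline{V_t-V_{t+1}}\times\{t+1\}$. For each gate of layer $t$, replace $W_{ab}\times[t+\frac13,t+\frac23]$ in the wall by the mapping cylinder of the corresponding homeomorphism. The result is $M_\beta$, and its handles are the sets $U_a\times\{T_a\}$. By local choices we triangulate everything with finitely many local pictures, whatever the circuit.

(1) Away from the mapping cylinders, let $\psi$ be the projection. The boundary of the mapping cylinder of a gate on $ab$ projects into the union of two cones and a tube. This union is contractible, and we extend $\psi$ into it by local choices. The Lipschitz bound, the degree and the count of simplices are then clear.

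Let $R_t$ be the union of the walls and roofs with index at least $t$, with the handles coned. We claim that $\psi$ is a homotopy equivalence from $R_t$ to $V_t$ with its handles coned. It is the identity on $\partial V_t\times\{t\}$. Assume the claim for $t+1$. Glueing on the roof gives an equivalence from the union of the roof and $R_{t+1}$ to the coned $V_t$. The wall, with its gates, is a product, so $R_t$ collapses to that union. This proves the claim by downward induction, and glueing on $\overline{M-V_0}$ shows that $\psi$ is an equivalence. Each step changes the bound on the tracks by an amount depending only on $v$ and the previous bound.

(2) The union of a mapping cylinder and the product which it replaced is a closed simply connected spin $5$--manifold. Hence it bounds. Attach a null-bordism, chosen from a finite list, to $Z$ at each gate. This gives a cobordism of bounded valence from $M$ to $M_\beta$.

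Locate a point of $V_t\times[t,t+1]$ at a point of the wall on the same handle or tube, at the same height. Locate a point of $M\times[-1,0]$ at its projection to height $0$, moved to the wall if it lies in $V_0$. Locate each null-bordism at its gate. This is Lipschitz and boundedly finite-to-one, with constants depending only on $v$. Its restriction to $M\times\{-1\}$ is $\ell$.

(3) Take a $3$--chain in $M^\circ$ bounded by $x$. By general position, push it off the tubes and push its boundary into $\bigcup W_a$. It now lies at height $0$ in $M_\beta$. Follow its boundary up the walls. At a gate the cycle is carried to a cycle in $W_{ab}$, which is homologous there to one in $W_a\cup W_b$ representing the transformed class. By height $T$, all of it has either become null-homologous or reached the boundaries of the new handles. Each layer moves it a bounded distance.
\end{proof}

\section{Squeezing}\label{squeeze}

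The objects to be squeezed are the following.

\begin{definition}
Let $M$ be a manifold, $\cu$ a set of disjoint handles, and $G$ a Lagrangian of $H(F(\cu))$. The triple $(M,\cu,G)$ is \emph{$C$--bounded} if
\begin{enumerate}
\item the valence of $M$ and the number of simplices in each handle are at most $C$;
\item $G$ dies within $C$;
\item the formation $(F(\cu),G)$ has complexity $C$, and is cobordant to $q(M)$ by a cobordism of complexity $C$.
\end{enumerate}
We write $\overline M=M[\cu]$.
\end{definition}

Let $S^c$ denote the $c$--neighborhood of a set $S$. A Lipschitz map $f\colon A\to B$ will be called a \emph{$2$--equivalence with constant $c$} if, for every subset $S\subset B$:
\begin{itemize}
\item $\diam f^{-1}(S)\le c(1+\diam S)$;
\item a loop, or a cycle of dimension at most $2$, in $f^{-1}(S)$ whose image is null-homotopic, respectively null-homologous, in $S$ is so itself in $f^{-1}(S^c)$;
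\item a cycle of dimension at most $2$ in $S$ is homologous in $S^c$ to the image of a cycle in $f^{-1}(S^c)$.
\end{itemize}
Lipschitz $c$--equivalences are examples. So is the attachment of $3$--cells of bounded size along spheres which are null-homologous in bounded neighborhoods, and so is a Lipschitz left inverse of such an attachment up to bounded homotopy. A composite of $2$--equivalences is a $2$--equivalence, with constant bounded in terms of their constants and Lipschitz constants.

\begin{lemma}[Squeezing with bounded complexity]\label{squeezing}
There is a constant $C_*$, depending only on $r$, with the following property. Given $C$, let $s$ be an integer which is sufficiently large in terms of $C$. Then for every $C$--bounded triple $(M,\cu,G)$ there are a $C_*$--bounded triple $(M',\cu',G')$ and a degree one map $f\colon\overline{M'}\to\overline M$ such that
\begin{enumerate}
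\item $f$ is $K_C2^{-s}$--Lipschitz;
\item the preimage of a unit ball meets at most $K_C2^{5s}$ simplices;
\item $f$ is a $2$--equivalence with a constant depending only on $r$, $C$ and $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
The plan is to refine $M$, and to create a fine formation representing $q$ together with its negative. We coarsen the negative one dyadic scale at a time, and finally cancel it against the old formation.

\smallskip\noindent\emph{Step 1: rescaling.}
Give $D=S^2\times D^3$ a Riemannian metric in which a collar of the boundary is the part $1\le t\le2$ of a cone $dt^2+t^2g_0$ on $S^2\times S^2$. Let $D_\mu$ be $D$ with the cone continued to $t=2\mu$.

A PL $5$--manifold can be smoothed cell by cell without obstruction, since there are no exotic twisted spheres in dimensions at most $4$. By local choices we obtain a smoothing of $M$, a copy of $D$ in the interior of each handle with the inclusion a homotopy equivalence, and a Riemannian metric extending the metrics on these copies. The metric has finitely many local isometry types, the list depending only on $C$ (compare \cite[Appendix]{MW}). Let $g_\mu$ be obtained by multiplying lengths by $\mu$ and then replacing each magnified copy of $D$ by $D_\mu$.

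There is a $\mu_0\ge2$, depending only on $C$, such that for $\mu\ge\mu_0$ the curvature of $g_\mu$ and the reciprocal of its injectivity radius are bounded by an absolute constant. A closed Riemannian $5$--manifold with such bounds has a smooth triangulation whose valence and bi-Lipschitz distortion are bounded by an absolute constant \cite[Appendix]{MW}. For $0\le j\le s$, let $M^j$ be such a triangulation for $\mu=2^{s-j}\mu_0$. Thus $M^0$ is the finest.

Halve lengths outside the sets $D_2$, and map $D_2$ to $D$ by a fixed diffeomorphism. This gives $K$--bi-Lipschitz homeomorphisms $M^{j-1}\to M^j$. There is also a $K_C$--bi-Lipschitz homeomorphism $M^s\to M$ which is the identity outside the copies of $D$. In the Riemannian metrics, the composite $M^0\to M^j$ is a similarity of ratio $2^{-j}$ outside the sets $D_{2^j}$. These sets have diameter at most $K2^j$, are at least $2^j$ apart, and are mapped onto the copies of $D$. Hence:
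\begin{itemize}
\item[($*$)] A set of diameter $2^j\rho$ in $M^0$ has image of diameter at most $K(\rho+1)$ in $M^j$. A set of diameter $\rho$ in $M^j$ has preimage of diameter at most $K2^j(\rho+1)$ in $M^0$.
\end{itemize}
Comparing volumes, the part of $M^j$ over a unit ball of $M$ has at most $K_C2^{5(s-j)}$ simplices. We locate each vertex of $M^j$ at a vertex of $M^0$ nearest to its preimage. By ($*$) this is at most $K$--to-one.

The core of each $D\subset M^0$ has size at most $K$. By simplicial approximation, general position and local choices, it is homotopic nearby to an embedded sphere in a subdivision of bounded size. A regular neighborhood $U^0_a$ of this sphere is a handle, since $w_2$ vanishes on it. We may assume that it has at most $K$ simplices.

For $s$ large, the homeomorphism $h\colon M^0\to M$ maps $U^0_a$ into the interior of $U_a$, by a homotopy equivalence. The region between $\partial U_a$ and $h(\partial U_a^0)$ is therefore a homology cobordism. It identifies the two intersection forms and the two meridians. So $G$ becomes a Lagrangian for $\cu^0=\{U^0_a\}$, which dies within a distance bounded in terms of $C$ and $s$.

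Compose $h$ with a map $M\to\overline M$ which collapses each handle to its cone point and stretches a collar. This induces a map
\begin{equation}\label{contract}
M^0[\cu^0]\longrightarrow\overline M .
\end{equation}
It is $K_C2^{-s}$--Lipschitz, because it is constant on each $D_\mu$. Its nontrivial point inverses are disjoint contractible polyhedra of bounded size, so it is a $c$--equivalence with $c=c(C,s)$.

\smallskip\noindent\emph{Step 2: the algebra.}
Consider the family of all manifolds $N$ whose valence is at most the absolute bound of Step~1. In the corresponding category $\ca$, choose formations $\Phi(N)$ and $\Psi(N)$ representing $q(N)$ and $-q(N)$. Their complexity is at most $K$, and so is that of the cobordism from $\Phi(N)$ to $q(N)$. We have the following equations in $L_5$:
\begin{align*}
0&=[\Phi(M^0)\oplus\Psi(M^0)]&&\text{over }M^0,\\
[\Psi(M^{j-1})]&=[\Psi(M^j)]&&\text{over }M^j,\quad1\le j\le s,\\
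[(F(\cu),G)\oplus\Psi(M^s)]&=0&&\text{over }M^s.
\end{align*}
Call them equations $0,1,\dots,s+1$. Apply Lemma~\ref{moves} to the family of all instances of equations $0,\dots,s$, for all $C$, $s$ and $M$. It shows that each is realized by at most $K$ moves of complexity $K$, with an auxiliary module $A$ of complexity $K$. Applying it to all instances of the last equation with $C$ fixed gives the same conclusion with $K_C$ in place of $K$. None of these constants depends on $s$.

\smallskip\noindent\emph{Step 3: the graph.}
Near each vertex of $M^0$ insert one trivial \emph{relay} handle and $K$ trivial \emph{storage} handles. Join two relays if their vertices are adjacent. Join each storage handle to its relay, and each $U^0_a$ to a nearby relay. By local choices these edges are realized by disjoint tubes in a subdivision of bounded size, which we still call $M^0$. We get a graph $\Gamma$ on a set $\cw$ of handles, to which Lemma~\ref{reglueing} applies with $v\le K$. The initial Lagrangian is the sum of $G$ and the longitudes of all the trivial handles. It dies within a distance bounded in terms of $C$ and $s$.

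Divide the storage handles into four banks. They are reserved for $\Phi(M^0)$, for the $\Psi(M^j)$ with $j$ even, for those with $j$ odd, and for auxiliary modules. To each basis element of one of the underlying modules we assign its own handle in the appropriate bank, at its location in $M^0$.

There is room for this, except possibly for the auxiliary module of the last equation, which may have $K_C$ elements at a vertex of $M^s$. Spread these over distinct vertices of $M^0$ within distance $2^s$ of their location. This is possible for $s$ large, and by ($*$) no vertex is then used more than $K$ times. Thus the number of storage handles at a vertex is independent of $C$ and $s$.

\smallskip\noindent\emph{Step 4: the circuit.}
The circuit has phases $0,\dots,s+1$, and phase $j$ performs the moves for equation $j$. After each phase, the auxiliary handles and those of the formation just removed again carry the span of their longitudes. So they can be reused. Write $\Phi(M^0)=(F',G')$. At the end the Lagrangian is the sum of $G'$ and the longitudes of all the handles not assigned to $F'$.

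Let $j\le s$. A swap takes at most $K$ layers. A shear is a product of commuting elementary shears, at most $K$ of which involve any one handle. To perform an elementary shear between handles $a$ and $b$, use exchanges to carry the summand at $a$ along a shortest path of relays to the relay of $b$. Apply the gate there, and undo the exchanges. By ($*$), the path has length at most $K2^j$ and meets at most $K$ of the other paths. So the elementary shears can be performed in $K$ batches with disjoint paths, and phase $j$ takes at most $K2^j$ layers.

Let $\Delta_j$ be the subgraph consisting of these paths and the handles assigned in equation $j$, with the edges to their relays. It has at most $K2^j$ vertices for each vertex of $M^j$. Similarly the last phase takes at most $K_C2^s$ layers, on a subgraph $\Delta_{s+1}$ with at most $K_C2^s$ vertices for each vertex of $M^s$.

Take $\Gamma_t=\Gamma$ during phase $0$, and $\Gamma_t=\bigcup_{i\ge j}\Delta_i$ during phase $j\ge1$. Over a unit ball of $M$, the total number of vertices of the graphs $\Gamma_t$ is then at most
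\begin{equation}\label{count}
K_C\sum_{j=0}^{s+1}2^j\sum_{i\ge j}2^{5(s-i)}2^i\ \le\ K_C2^{5s}.
\end{equation}

\smallskip\noindent\emph{Step 5: the new triple.}
Put $M'=(M^0)_\beta$, and let $\cu'$ consist of the handles assigned to $F'$. These are leaves of $\Gamma$ which are not used after phase $0$, so they have $T_a\le K$. Each basis element of $G'$ is the image under phase $0$ of a combination of longitudes of trivial handles within distance $K$. By Lemma~\ref{reglueing}(3), $G'$ dies within $K$. The formation $(F',G')$ is cobordant to $q(M^0)$ with complexity $K$, and hence to $q(M')$ with complexity $K$ by Lemma~\ref{reglueing}(2). With Lemma~\ref{reglueing}(1), this shows that $(M',\cu',G')$ is $C_*$--bounded, where $C_*$ depends only on $r$.

Let $f$ be the composite
\[
M'[\cu']\longrightarrow M'[\cw]\xrightarrow{\ \psi\ }M^0[\cw]\longrightarrow M^0[\cu^0]\longrightarrow\overline M .
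\]
The third map sends the ball around each coned trivial handle back to the original ball, fixing the boundary. The fourth is \eqref{contract}. All four have degree one, and the first three are $K$--Lipschitz. This gives (1), and (2) follows from \eqref{count} and Lemma~\ref{reglueing}(1).

For (3), let ``bounded'' mean bounded in terms of $r$, $C$ and $s$. The longitude of a handle in $\cw-\cu'$ is the image under $\beta$ of a combination of basis elements of the initial Lagrangian at bounded distance. By Lemma~\ref{reglueing}(3) with $T=L$, it dies in a bounded neighborhood. So the first map attaches $3$--cells along spheres which are null-homologous in bounded neighborhoods. The third map is a left inverse, up to bounded homotopy, of such an attachment. The other two are $c$--equivalences with $c$ bounded. Hence $f$ is a $2$--equivalence with bounded constant.
\end{proof}

\begin{remarks}
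(1) The lemma can be iterated with fixed constants because $C_*$ does not depend on $C$.

(2) The algebra has integer coefficients, and we do not ask $M'$ to be simply connected at its own unit scale. Its short loops will be contracted at a scale which is much larger, but still bounded. That scale does not enter the next application of the lemma.
\end{remarks}

\section{Proof of Theorem \ref{main}}\label{proof}

In this section we prove existence. The case $Q\le n$ is treated in Section~\ref{variations}.

Since $L_5(\bz)=0$, a triangulated torus $T^5$ with no handles is a $C$--bounded triple for some $C$. Apply Lemma~\ref{squeezing} to it once. Then apply the lemma repeatedly, with $C=C_*$ and a fixed large $s$. We obtain $C_*$--bounded triples $(M_k,\cu_k,G_k)$, $k\ge1$, and degree one maps
\[
T^5\longleftarrow Y_1\longleftarrow Y_2\longleftarrow\cdots,\qquad Y_k=\overline{M_k}.
\]
The maps $Y_{k+1}\to Y_k$ are $\theta$--Lipschitz, and preimages of unit balls meet at most $N$ simplices, where $\theta=K2^{-s}<1/2$ and $N=K2^{5s}$. They are $2$--equivalences with a common constant. From now on, ``bounded'' means bounded independently of $k$.

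Let $X$ be the inverse limit, with projections $p_k\colon X\to Y_k$. It is a continuum of dimension at most $5$. Give it the metric
\[
d(x,y)=\sup_{k\ge1}\ \theta^k\min\{1,d(p_kx,p_ky)\}.
\]
If $d(p_kx,p_ky)\le c$ with $c\ge1$, then $d(x,y)\le c\theta^k$. If $d(x,y)<\epsilon\theta^k$ with $\epsilon\le1$, then $d(p_kx,p_ky)<\epsilon$. So an open ball of radius $\theta^k$ is covered by $N^j$ sets of diameter at most $2\theta^{k+j}$, and the Assouad dimension satisfies
\begin{equation}\label{assouad}
\dim_AX\le\frac{\log N}{\log(1/\theta)} .
\end{equation}
The right side tends to $5$ as $s\to\infty$.

To study the topology of $X$, we first turn the $Y_k$ into Poincar\'e complexes. Fix $\eta\in(0,1)$ such that every set of diameter less than $\eta$ in a $5$--dimensional complex lies in the open star of a vertex.

\begin{lemma}\label{loops}
For each $\rho$ there is a $\rho'$ such that, for all large $k$, every loop in a $\rho$--ball of $Y_k$ contracts in the concentric $\rho'$--ball.
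\end{lemma}

\begin{proof}
Choose $j$ with $2\rho\theta^j<\eta$, and let $k>j$. The image of the loop in $Y_{k-j}$ contracts in a star. The map $Y_k\to Y_{k-j}$ is a $2$--equivalence with a constant depending only on $j$.
\end{proof}

Write $g\colon G_k\to H=H(F(\cu_k))$ for the Lagrangian. For a basis element $b$ of $G_k$, choose a $3$--chain in $M_k^\circ$ near $b$ with boundary $g(b)$. Coning off its boundary gives a $3$--cycle $z_b$ in a ball of bounded radius in $Y_k$. For $k$ large, Lemma~\ref{loops} shows that the inclusion of this ball in a larger bounded ball factors through a simply connected complex. In such a complex $\pi_3\to H_3$ is onto. So $z_b$ is homologous in the larger ball to a sphere. Attach a $4$--cell, located at $b$, along this sphere for each $b$. Call the result $X_k$, and give it the fundamental class of $Y_k$.

\begin{lemma}\label{duality}
Cap product $C^{5-*}(X_k)\to C_*(X_k)$ is a chain equivalence of bounded radius.
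\end{lemma}

\begin{proof}
All the equivalences below have bounded radius. The map factors as
\[
C^{5-*}(X_k)\to C^{5-*}(Y_k)\to C_*(Y_k)\to C_*(X_k).
\]
The mapping cone of the first map is equivalent to $G_k^*$ in degree $2$. That of the third is equivalent to $G_k$ in degree $4$.

For the second, duality for $(M_k^\circ,\partial M_k^\circ)$ reduces the computation to the cones on the $\partial U_a$. The homology of such a cone relative to its base is $\bz$ in degree $5$ and $H_2(\partial U_a)$ in degree $3$. Its cohomology accounts for the $\bz$. So the mapping cone of the second map is equivalent to $H$ in degree $3$.

The mapping cone of the composite is therefore equivalent to a complex
\[
G_k\longrightarrow H\longrightarrow G_k^*
\]
whose differentials are the connecting maps. The first sends $b$ to the local class of $z_b$ at the cone points, which is $\pm g(b)$. The second sends $x$ to the cohomology class dual to the cycle $x\subset M_k^\circ$, evaluated on the cycles $z_b$. Its value on $z_b$ is $\pm x\cdot g(b)$. So, up to the sign of each differential, this is the split exact sequence of the Lagrangian. It has a contraction of radius $C_*$.
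\end{proof}

\begin{lemma}\label{equivalence}
There is an integer $m\ge1$ such that, for all large $k$, the map $Y_{k+m}\to Y_k$ extends to a map $\phi\colon X_{k+m}\to Y_k\subset X_k$ which is a homotopy equivalence $X_{k+m}\to X_k$ with tracks of bounded diameter, measured in $Y_k$.
\end{lemma}

\begin{proof}
The attaching spheres have bounded diameter. Choose $m$ so that their images in $Y_k$ lie in open stars, and extend over the $4$--cells inside these stars.

Measure all distances in $Y_k$. The map $\phi$ has degree one. By Lemma~\ref{duality} and naturality of the cap product, the duality maps satisfy
\begin{equation}\label{natural}
\mathcal D_{X_k}\simeq\phi_*\,\mathcal D_{X_{k+m}}\,\phi^*
\end{equation}
with bounded radius. So $\phi_*$ has a right inverse up to bounded chain homotopy. As $Y_{k+m}\to Y_k$ is a $2$--equivalence, every cycle of degree at most $3$ in the mapping cone of $\phi_*$ now bounds in a bounded neighborhood of its support. Working one basis element at a time, we get a bounded chain contraction of the cone through degree $3$.

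Its transpose shows that $\phi^*$ is an isomorphism, up to bounded enlargement of supports, on cohomology of degree at most $2$. By \eqref{natural}, $\phi_*$ is such an isomorphism on homology of degree at least $3$. Hence the whole mapping cone has a bounded contraction.

We finish with the eventual Hurewicz theorem \cite[Section 5]{Q79}. It says that, in a sufficiently long nested sequence of pairs, if the inclusions are trivial on $\widetilde H_0$ and $\pi_1$ of both spaces and on relative homology through a given degree, then the composite is trivial on relative homotopy through that degree. Apply this to the parts of the mapping cylinder of $\phi$ and of $X_{k+m}$ which lie over concentric balls in $Y_k$. Preimages of bounded sets are bounded, so Lemma~\ref{loops} supplies the hypothesis on $\pi_1$ for both spaces. Only finitely many radii are needed, and they are independent of $k$. Deforming the cells of the mapping cylinder into $X_{k+m}$, one dimension at a time, gives the inverse and the homotopies.
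\end{proof}

\subsection*{The limit is an LLC homology manifold}
Let $k$ run through the large multiples of $m$, and let $\gamma\colon X_k\to X_{k+m}$ be the homotopy inverses. The maps $\phi$ give continuous maps $X_k\to Y_j$ for $j\le k-m$. The tracks in Lemma~\ref{equivalence} have images of bounded diameter in $Y_{k-m}$. Their images in $Y_j$ thus have diameter at most $c\theta^{k-j}$. Here and below, $c$ denotes a constant independent of $j$ and $k$.

Consequently, for fixed $j$ and $k$, the composites
\[
X_k\xrightarrow{\ \gamma\cdots\gamma\ }X_l\longrightarrow Y_j
\]
converge uniformly as $l\to\infty$. The limits define a map $\tau_k\colon X_k\to X$ with $\tau_k=\tau_{k+m}\gamma$. The images of $y$ and of $\tau_k(y)$ in $Y_{k-m}$ are a bounded distance apart. So $\tau_k$ carries a set with bounded image in $Y_{k-m}$ to a set of diameter at most $c\theta^k$, and $\tau_kp_k$ converges uniformly to the identity. We have
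\[
\tau_kp_k=\tau_{k+m}\gamma\phi\,p_{k+m}\simeq\tau_{k+m}p_{k+m}
\]
with tracks of diameter at most $c\theta^k$. Concatenating these homotopies gives $\tau_kp_k\simeq1_X$, with tracks of diameter at most $c\theta^k$. Concatenating the homotopies $\phi\gamma\simeq1$ likewise gives $p_k\tau_k\simeq1$, with bounded tracks.

Let $B\subset X$ be a ball of radius less than $\eta\theta^k/2$. Then $p_k(B)$ lies in an open star. Deform $B$ to $\tau_kp_k(B)$, and then apply $\tau_k$ to the contraction of the star. This contracts $B$ in a set of diameter at most $c\theta^k$. The scales $\theta^k$ form a geometric progression, so $X$ is LLC. Being compact, finite-dimensional and locally contractible, it is an ENR.

The fundamental classes of the $X_k$ correspond to one class $[X]\in H_5(X)$. By Lemma~\ref{duality} and the equivalences just constructed, cap product with $[X]$ is an $\epsilon$--chain equivalence over $X$ for every $\epsilon>0$. It therefore induces isomorphisms $H_c^{5-j}(O)\to H_j(O)$ for every open set $O$, as all the cycles and cocycles involved have compact support in $O$. Taking $O=X$ and $O=X-\{x\}$, the five lemma gives $H_j(X,X-\{x\})\cong H^{5-j}(\{x\})$. Thus $X$ is a homology $5$--manifold (compare \cite[Proposition 4.5]{BFMW}).

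\subsection*{The index}
We have
\[
L^5(\bz[\bz^5])\otimes\bq\cong H_5(T^5;\bq)\oplus H_1(T^5;\bq).
\]
Write $\pi$ for the projection to $H_5(T^5;\bq)=\bq$. If a compact oriented homology $5$--manifold has a degree one map to $T^5$, then $\pi$ of its symmetric signature is its index \cite{Q87}, \cite[Section 25]{R92}. The symmetric signature is a homotopy invariant, so
\[
\pi\sigma(M_k)=1,\qquad \pi\sigma(X_k)=\iota(X).
\]

For $k$ large, balls of bounded radius in $M_k$ have very small images in $T^5$. All our modules and matrices then lift to $\bz[\bz^5]$. Up to homotopy, $X_k$ is $M_k$ with $3$--cells attached to the cores of the handles and a $4$--cell attached for each basis element of $G_k$. So the degree one map $M_k\to X_k$ has kernel complex $G_k\to H/F(\cu_k)$, in degrees $3$ and $2$.

Here $H/F(\cu_k)$ is generated by the cores. The generator $b$ is represented by the chosen $3$--chain in $M_k^\circ$, completed inside the handles by meridian discs. The duality of the kernel is given by the intersection numbers of these chains with the cores, that is, by the meridional component $G_k\to F(\cu_k)$ of $g$. This is Wall's description of an odd-dimensional kernel by a formation \cite[Chapter 6]{W70}, \cite{R80}. Rationally, the kernel is thus the symmetrization of $(F(\cu_k),G_k)$, up to a sign which depends only on conventions.

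This formation is cobordant to $(rE_8)\otimes\sigma(M_k)$, and $E_8$ has signature $8$. Since $\sigma(M_k)$ is the sum of $\sigma(X_k)$ and the class of the kernel, we obtain
\[
\iota(X)=1\mp8r .
\]
Every element of $1+8\bz$ occurs for a suitable $r$.

\subsection*{Ahlfors regularity}
Given $Q>5$, use \eqref{assouad} to choose $s$ with $\dim_AX<Q$. A complete, uniformly perfect metric space of Assouad dimension less than $Q$ is quasisymmetrically equivalent to an Ahlfors $Q$--regular space \cite[Theorem 14.16]{H}. A nondegenerate continuum is uniformly perfect, and quasisymmetries preserve the LLC property. This proves existence for $n=5$. For $n>5$, take the product of a $(Q-n+5)$--regular example with the flat torus $T^{n-5}$. \qed

\section{Variations}\label{variations}

\subsection{Rescaled limits}
We need one more known property of the index. Quinn computes it from any sufficiently fine approximation to the chain complex of the space over a ball, so it is a controlled homotopy invariant \cite{Q83,Q87}. This is how it is used in \cite{GPW}. The precise statement is:
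\begin{itemize}
\item[($**$)] Let $O$ be a nonempty relatively compact open subset of a metric homology $n$--manifold $Z$. There is an $\epsilon>0$ such that, if a homology $n$--manifold $Z'$ is $\epsilon$--homotopy equivalent to $Z$ over $O$, then $\iota(Z')=\iota(Z)$.
\end{itemize}

\begin{lemma}\label{tangent}
Let $Z$ be a proper, LLC, Ahlfors $Q$--regular homology $n$--manifold. Let $Y$ be a pointed Gromov--Hausdorff limit of rescalings $t_jZ$, where $t_j\diam Z\to\infty$. Then $Y$ is an unbounded, proper, LLC, Ahlfors $Q$--regular homology $n$--manifold, and $\iota(Y)=\iota(Z)$.
\end{lemma}

\begin{proof}
Ahlfors regularity passes to the limit, so $Y$ is finite-dimensional. The spaces $t_jZ$ have a common linear contractibility function. By the standard results on finite-dimensional limits of such spaces \cite{GPW,Da}, $Y$ is LLC, and over any fixed ball it is $\epsilon_j$--homotopy equivalent to $t_jZ$, with $\epsilon_j\to0$. The duality argument of Section~\ref{proof}, applied over balls, shows that $Y$ is a homology $n$--manifold. Now apply ($**$) to $Y$.
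\end{proof}

\subsection{The case $Q\le n$}
Hausdorff dimension is at least topological dimension, so $Q<n$ is impossible. Let $X$ be a compact, LLC, Ahlfors $n$--regular homology $n$--manifold. We show that $\iota(X)=1$, which completes the proof of Theorem~\ref{main}. For topological manifolds, the existence of Euclidean tangents under these hypotheses is due to G.~C.~David \cite{Da}; see also Basso, Marti and Wenger \cite{BMW}.

Since $X$ has dimension $n$, some map $X\to\br^n$ has a stable value. After approximating and scaling, we get a nonempty open set of $1$--Lipschitz maps whose images have interior. Bate \cite[Theorem 1.1]{B} proves that, on a purely $n$--unrectifiable set of finite $n$--measure and positive lower density, a residual set of $1$--Lipschitz maps have images of measure zero. Hence $X$ is not purely $n$--unrectifiable.

It follows that $X$ contains a compact set $E$ of positive measure which is bi-Lipschitz equivalent to a set $E'\subset\br^n$ \cite{K}. Choose a density point of $E$ corresponding to a density point of $E'$. By Ahlfors regularity, $X$ and $E$ have the same blow-ups at this point, and these are bi-Lipschitz equivalent to $\br^n$. Lemma~\ref{tangent} gives $\iota(X)=1$. \qed

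\subsection{Disjoint discs}
For $n\ge7$ our examples are locally products of a homology manifold with $\br^2$. They therefore have the disjoint discs property \cite{D}. So the index is the only obstruction to their being manifolds.

\section{Relations to coarse geometry}\label{bounded}

In this section we pass from small scales to large ones.

\begin{proof}[Proof of Theorem \ref{coarse}]
Let $X$ be an exotic example from Theorem~\ref{main}. Let $Y$ be a limit of rescalings $t_jX$ with $t_j\to\infty$; one exists by Gromov's compactness theorem. By Lemma~\ref{tangent}, $Y$ is an exotic homology $n$--manifold. It is Ahlfors regular and LLC at all scales. So it is uniformly contractible, of bounded geometry and of polynomial growth.

Suppose that $Y$ is coarsely equivalent to a uniformly contractible manifold $P$. Both spaces are finite-dimensional and uniformly contractible. The usual induction over skeleta therefore gives a proper homotopy equivalence $P\to Y$ whose tracks have bounded diameter in $Y$. Comparing cohomology with compact supports shows that $P$ is an $n$--manifold without boundary.

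Let $Y_\infty$ be a limit of rescalings $t_jY$ with $t_j\to0$. Then $\iota(Y_\infty)=\iota(Y)\ne1$ by Lemma~\ref{tangent}. The tracks have diameter $O(t_j)$ in $t_jY$. So $P$ is $\epsilon$--homotopy equivalent to $Y_\infty$ over a fixed ball, for every $\epsilon>0$. This contradicts ($**$).

For the hyperbolic example, give $Z=Y\times(0,\infty)$ the metric of Bonk and Schramm \cite{BS}:
\[
d\big((y,h),(y',h')\big)=2\log\frac{d(y,y')+\max\{h,h'\}}{\sqrt{hh'}} .
\]
This is a Gromov hyperbolic homology $(n+1)$--manifold of index $\iota(Y)$. Its balls about $(y,h)$ are cofinal with the sets $B(y,Rh)\times[h/R,Rh]$, uniformly in $(y,h)$. Hence $Z$ is proper, uniformly contractible and of bounded geometry.

If $Z$ were coarsely equivalent to a uniformly contractible manifold $P$, there would again be a proper homotopy equivalence $P\to Z$ with bounded tracks. Compose it with the homeomorphism
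\[
Z\to Y\times\br,\qquad (y,h)\mapsto(y,\,2+T^{-1}\log h).
\]
Over $Y\times[-1,1]$ the tracks now have diameter $O(e^{-T}+T^{-1})$. For $T$ large, ($**$) gives $\iota(Y\times\br)=1$, a contradiction.
\end{proof}

\end{document}
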